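\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=2.65cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\setminus}
\newcommand{\Po}{P^{\mathrm{ord}}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\Y}[1]{\langle #1\rangle}
\DeclareMathOperator{\km}{km}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainagain}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
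\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Stably embedding surfaces in $4$-manifolds without dual spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Surfaces in 4-manifolds, Kervaire--Milnor invariant, stable embedding}

\begin{abstract}
We compute the Kervaire--Milnor invariant of every generically immersed compact surface in every $4$-manifold, removing the dual spheres from the main theorem of Kasprowski, Powell, Ray, and Teichner. The invariant vanishes exactly when an explicit quadratic equation has a solution, and exactly when the surface is stably regularly homotopic to an embedding. The equation cannot be linearised, and its solubility is undecidable for surfaces in the $4$-ball.
\end{abstract}
\maketitle

\section{Introduction}

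When can an immersed surface in a topological $4$-manifold be deformed to a locally flat embedding? The first obstruction is the self-intersection number $\mu$, which vanishes exactly when the double points can be paired by Whitney discs. The second is the Kervaire--Milnor invariant $\km$, which records whether those discs can be moved off the surface. It originates in \cite{KM,Matsumoto}. In the presence of algebraically dual spheres, it was computed for discs and spheres by Freedman--Quinn~\cite{FQ} and Stong~\cite{Stong}, and for all compact surfaces by Kasprowski, Powell, Ray, and Teichner~\cite{KPRT}. The purpose of this article is to compute it without dual spheres, in the following generality.

\begin{convention}\label{convention}
The letter $M$ denotes a connected topological $4$-manifold with fundamental group $\pi$, and $\Sigma$ a compact surface with components $\Sigma_1,\dots,\Sigma_m$. Neither need be orientable. The map $F=\{f_i\}\colon(\Sigma,\partial\Sigma)\looparrowright(M,\partial M)$ is a generic immersion. All homotopies of $F$ are relative to $\partial\Sigma$.
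\end{convention}

A collection $\W$ of Whitney discs pairing all the double points of $F$ is \emph{convenient} if the discs are framed and generically immersed, their interiors are transverse to $F$, and their boundaries are disjoint and embedded. Such a collection exists if and only if $\mu(F)=0$. We write $t(F,\W)\in\Z/2$ for the parity of the number of points in which the interiors meet $F$. The invariant $\km(F)\in\Z/2$ is defined to be zero if some immersion obtained from $F$ by finger moves has a convenient collection with no such points \cite[Definition~1.4]{KPRT}.

The result that we extend is part (b) below. Part (a) may be taken as the definition of the term $b$-characteristic.

\begin{theorem}[{\cite[Theorems~1.9 and~1.6]{KPRT}}]\label{thm:KPRT}
Let $\W$ be a convenient collection for $F$.
\begin{enumerate}[(a)]
\item $F$ is $b$-characteristic if and only if $t(F',\W')=t(F,\W)$ for every $F'$ regularly homotopic to $F$ and every convenient collection $\W'$ for $F'$.
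\item Suppose that $F$ has algebraically dual spheres. Let $F^\tw$ consist of the components that have no framed algebraically dual sphere, and let $\W^\tw\subseteq\W$ pair its double points. Then $\km(F)=t(F^\tw,\W^\tw)$ if $F^\tw$ is $b$-characteristic, and $\km(F)=0$ otherwise.
\end{enumerate}
\end{theorem}

Without dual spheres, a parity does not carry enough information. We refine $t(F,\W)$ to a count $\tau(F,\W)$ in an abelian group $T(F)$, generated by triples of sheets of $F$ in the universal cover of $M$ (Definitions~\ref{def:T} and~\ref{def:tau}). Annuli and M\"obius bands in $M$ with boundary on $F$ generate a second abelian group $\HH(F)$ (Definition~\ref{def:H}), and counting their intersections gives a function
\[
\Theta_\W\colon\HH(F)\longrightarrow T(F)
\]
(Definition~\ref{def:Theta}). The word \emph{stably} will mean: in $M\#n(S^2\times S^2)$ for some $n\geq0$, with the sums formed away from $F$. Here is our main result.

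\begin{theorem}[Stable surface embedding theorem]\label{thm:main}
Let $F$ be as in Convention~\ref{convention}, with $\mu(F)=0$, and let $\W$ be any convenient collection for $F$. The following are equivalent.
\begin{enumerate}[(i)]
\item $\km(F)=0$.
\item The equation $\tau(F,\W)+\Theta_\W(b)=0$ has a solution $b\in\HH(F)$.
\item $F$ is stably regularly homotopic to an embedding.
\end{enumerate}
\end{theorem}

If $\mu(F)\neq0$ then (i) and (iii) both fail, so the theorem determines $\km(F)$ in all cases. With dual spheres, the equation in (ii) collapses to one in $\Z/2$ and we recover Theorem~\ref{thm:KPRT}\,(b); see Example~\ref{ex:duals}.

The stabilisation in (iii) cannot be omitted, as is shown by an immersed disc bounded by a knot with zero Arf invariant and nonzero signature. It can be omitted when $F$ has algebraically dual spheres and $\pi$ is good, by \cite[Theorem~1.2]{KPRT}. Recent preprints assert that amenable groups are good~\cite{Krushkal} and that nonabelian free groups are not~\cite{OpenAI}. We use neither these results nor the disc embedding theorem.

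\subsection{The indeterminacy is quadratic}

For discs and spheres in an oriented $4$-manifold, the count $\tau$ and the equivalence of (i) and (ii) are due to Schneiderman and Teichner~\cite{ST01}. The equivalence with (iii) is then \cite[Corollary~1]{Sch}, and the same paper of Schneiderman extends $\tau$ to certain annuli. In these cases the indeterminacy of $\tau$ is a subgroup. The problem of finding the corresponding indeterminacy for arbitrary compact surfaces is raised in \cite[Section~3.7]{KPRT}. The next theorem solves it. In the statement, a regular homotopy from $F$ to $F'$ is used to identify $T(F')$ with $T(F)$.

\begin{theorem}\label{thm:values}
Let $\W$ be a convenient collection for $F$. As $F'$ ranges over the results of regular homotopies of $F$, and $\W'$ over the convenient collections for $F'$, the values $\tau(F',\W')$ form exactly the set
\[
V(F):=\tau(F,\W)+\Theta_\W(\HH(F)).
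\]
Moreover
\[
\Theta_\W(b+b')=\Theta_\W(b)+\Theta_\W(b')+\lambda_\Sigma(b,b'),
\]
where $\lambda_\Sigma\colon\HH(F)\times\HH(F)\to T(F)$ is a symmetric biadditive pairing that counts the crossings in $\Sigma$ between the boundaries of bands.
\end{theorem}

Given generators $b_j$ of $\HH(F)$, it follows that $\km(F)=0$ if and only if there are integers $n_j$, almost all zero, with
\[
\tau(F,\W)+\sum_j n_j\Theta_\W(b_j)+\sum_j\binom{n_j}{2}\lambda_\Sigma(b_j,b_j)+\sum_{j<k}n_jn_k\lambda_\Sigma(b_j,b_k)=0.
\]
Every coefficient is a finite count of intersection points. The new ingredient in the proof is Proposition~\ref{prop:homology}: a collection of Whitney discs is a $1$-chain in a space of chords of $F$, and $\tau$ depends only on the homology class of this chain.

The quadratic terms appear as soon as one adds a \emph{trivial tube}, that is, forms the ambient connected sum with an unknotted torus in $S^4$. Below, $\Lambda$ is the group generated by the signed sheets of $F$, and $\Y{x,u,v}\in T(F)$ is the class of a triple; see Section~\ref{sec:sheets}.

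\begin{theorem}\label{thm:tube}
Suppose that $\mu(F)=0$, and let $F^+$ be obtained by adding a trivial tube to $f_i$. For any signed sheet $x$ over $\Sigma_i$ we have
\[
V(F^+)=V(F)+\{\Y{x,u,v}\mid u,v\in\Lambda\}\subseteq T(F)=T(F^+).
\]
\end{theorem}

For a connected surface with an algebraically dual sphere, one trivial tube kills $\km$ \cite[Corollary~1.8]{KPRT}. In general no fixed number suffices, and no quotient of $T(F)$ carries a complete obstruction.

\begin{corollary}\label{cor:nonlinear}
For every $g\geq1$ there is a generic immersion $F$ of a connected oriented surface of genus $g$ in $S^1\times D^3$, with $\mu(F)=0$ and $\km(F)=1$, such that every homomorphism from $T(F)$ that is constant on $V(F)$ is zero. It is obtained from an immersed disc by adding $g$ trivial tubes.
\end{corollary}

\subsection{Homotopy versus regular homotopy}

Every map of $\Sigma$ that embeds $\partial\Sigma$ in $\partial M$ is homotopic to a generic immersion $F$ for which the coefficient of $1\in\pi$ in each $\mu(f_i)$ vanishes. If $\mu(F)\neq0$, then $F$ is not stably homotopic to an embedding. Otherwise the question reduces to finitely many applications of Theorem~\ref{thm:main}, as follows.

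Let $I$ be the set of $i$ for which some orientation-reversing loop in $\Sigma_i$ is null-homotopic in $M$. For $\mathbf k\in\Z^I$, form $F_{\mathbf k}$ by adding $2k_i$ cusps to $f_i$ for each $i\in I$, counted with sign in a fixed chart.

\begin{theorem}\label{thm:homotopy}
Suppose that $\mu(F)=0$. Then $F$ is stably homotopic to an embedding if and only if $\km(F_{\mathbf k})=0$ for some $\mathbf k\in\{0,1,2,3\}^I$.
\end{theorem}

\subsection{Applications to links}

Let $L\subseteq S^3$ be an oriented $m$-component link with vanishing linking numbers. It bounds immersed discs $\Delta$ in $D^4$ with $\mu(\Delta)=0$. Here $\Lambda=\Z^m$, with basis $x_1,\dots,x_m$, and $V(\Delta)$ is a single element $\tau(L)$. Up to sign this is the invariant $\tau_1(L)$ of \cite{Sch}. It records the triple linking numbers, the mod~$2$ Sato--Levine invariants, and the Arf invariants of $L$. The case $g_1=\dots=g_m=0$ of the next result is \cite[Corollary~2]{Sch}; see also \cite{CN}.

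\begin{corollary}\label{cor:links}
The components of $L$ bound disjoint, locally flat, null-homologous, connected oriented surfaces of genera $g_1,\dots,g_m$ in $D^4\#n(S^2\times S^2)$ for some $n$ if and only if
\[
\tau(L)=\sum_{i=1}^m\sum_{r=1}^{g_i}\Y{x_i,u_{ir},v_{ir}}\qquad\text{for some }u_{ir},v_{ir}\in\Z^m.
\]
\end{corollary}

These equations are as hard as arbitrary Diophantine equations. Thus condition (ii) of Theorem~\ref{thm:main} cannot be improved to a decision procedure, even in the $4$-ball.

\begin{theorem}\label{thm:undecidable}
No algorithm takes a diagram of a link $L$ with vanishing linking numbers, together with integers $g_1,\dots,g_m\geq0$, and computes $\km(F)$. Here $F$ is a generic immersion in $D^4$ of connected oriented surfaces of genera $g_1,\dots,g_m$, bounded by the components of $L$, with $\mu(F)=0$.
\end{theorem}

\subsection*{Outline of the paper}
Section~\ref{sec:basic} introduces the groups $T(F)$ and $\HH(F)$. In Section~\ref{sec:formula} we define $\tau$ and $\Theta$, and deduce Theorem~\ref{thm:values} from the homology invariance of $\tau$, which is proved in Section~\ref{sec:homology}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main} and Theorem~\ref{thm:homotopy} in Section~\ref{sec:homotopy}. The remaining results are proved in Section~\ref{sec:applications}.

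\section{Sheets, chords, and bands}\label{sec:basic}

After fixing our conventions on immersions, we define the target group of our counts. We then describe Whitney discs and bands as $1$-chains in a single space.

\subsection{Generic immersions}

We use the topological theory of normal bundles, transversality, and generic immersions from \cite[Chapters~8 and~9]{FQ} and \cite[Section~2.1]{KPRT}. By \cite[Theorem~2.8]{KPRT}, $F$ is smooth in some smooth structure on $M$, after a point has been deleted if $M$ is compact. Tangent vectors refer to such a structure. All our discs and bands, and their homotopies, can be pushed off the deleted point.

A regular homotopy is a sequence of ambient isotopies, finger moves, and their inverses, the Whitney moves. A finger move takes place in an arbitrarily thin neighbourhood of its guiding arc, so it can be made to avoid any finite family of discs and bands. Its two new double points are paired by a \emph{standard} Whitney disc, which is framed and embedded, with interior disjoint from the surface.

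\subsection{Sheets and the target group}\label{sec:sheets}

Let $\wt M$ be the universal cover of $M$, with a fixed orientation, and put $\wt\Sigma:=\Sigma\times_M\wt M$. A \emph{sheet} is a component of $\wt\Sigma$. Let
\[
\Lambda:=H_0(\wt\Sigma;\Z^{w}),
\]
where $\Z^w$ is the orientation system of $\wt\Sigma$. This $\Z[\pi]$-module has one summand $\Z$ for each orientable sheet and one summand $\Z/2$ for each nonorientable sheet. A point of $\wt\Sigma$ with a local orientation determines a generator $x$ of one summand, which we call a \emph{signed sheet}. Two locally oriented points give the same signed sheet exactly when some path in $\wt\Sigma$ carries one to the other.

\begin{definition}\label{def:T}
Write $\Y{x,y,z}$ for $x\otimes y\otimes z$. The group $T(F)$ is the quotient of $\Lambda\otimes_\Z\Lambda\otimes_\Z\Lambda$ by the following relations, for all signed sheets $x,y,z$ and all $g\in\pi$:
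\begin{align}
\Y{gx,gy,gz}&=\Y{x,y,z},\label{T1}\\
\Y{x,y,z}&=-\Y{y,x,z}=-\Y{x,z,y},\label{T2}\\
\Y{x,x,y}&=\Y{x,y,y}.\label{T3}
\end{align}
\end{definition}

Both sides of \eqref{T3} have order at most two, by \eqref{T2}. For spheres in an oriented manifold, \eqref{T2} and \eqref{T3} correspond to the relations BC, SC, and FR of \cite{ST01}.

\subsection{The space of chords}

An \emph{ordered chord} is a triple $(s,\kappa,s')$, where $s,s'\in\Sigma$ and $\kappa$ is a path in $M$ from $F(s)$ to $F(s')$. The ordered chords form a space $\Po$, which fibres over $\Sigma\times\Sigma$ and on which $\Z/2$ acts by reversal. Put
\[
P=P(F):=\Po\times_{\Z/2}S^\infty .
\]
This space is familiar from the work of Dax~\cite{Dax} and Hatcher--Quinn~\cite{HQ}. Since $S^\infty$ is contractible, we suppress that coordinate and call the points of $P$ \emph{chords}.

There is an infinite cyclic local system $\OO$ on $P$. Its fibre at $(s,\kappa,s')$ is the tensor product of the orientation groups of $\Sigma$ at $s$, of $\Sigma$ at $s'$, and of $M$ along $\kappa$. Reversal interchanges the first two factors, without a sign.

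\begin{definition}\label{def:H}
The \emph{band group} of $F$ is $\HH(F):=H_1(P;\OO)$.
\end{definition}

A homotopy from $F$ to $F'$ induces a homotopy equivalence $P(F)\simeq P(F')$, and identifies the groups $\Lambda$, $T$, and $\HH$ of the two maps.

\begin{lemma}\label{lem:H1}
Let $X$ be a component of $P$, let $G=\pi_1(X)$, and let $K\leq G$ consist of the loops along which $\OO$ is trivial. Fix a generator of $\OO$ at the basepoint. The resulting homomorphism $K\to H_1(X;\OO)$ is onto. Its kernel is generated by the commutators of elements of $K$ and the squares of elements of $G\sm K$.
\end{lemma}

\begin{proof}
If $K=G$, this is the Hurewicz theorem. Otherwise, the coefficient sequence $0\to\Z\to\Z[G/K]\to\OO\to0$ gives an exact sequence
\[
G^{\mathrm{ab}}\xrightarrow{\ \mathrm{tr}\ }K^{\mathrm{ab}}\longrightarrow H_1(X;\OO)\longrightarrow\Z\xrightarrow{\ 2\ }\Z .
\]
The elements $h\in G\sm K$ generate $G$, and the transfer of such an element is $h^2$.
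\end{proof}

\begin{remark}
Generators of $\HH(F)$ can be found from the fibration $\Po\to\Sigma\times\Sigma$. It exhibits $\pi_1(\Po,\kappa)$ as an extension, by a quotient of $\pi_2(M)$, of the group of pairs $(\alpha,\beta)\in\pi_1(\Sigma,s)\times\pi_1(\Sigma,s')$ with $F\alpha\simeq\kappa\cdot F\beta\cdot\kappa^{-1}$. This group has index at most two in $\pi_1(P,\kappa)$.
\end{remark}

\subsection{Whitney discs and bands as chains}

A path in $\Po$ is a \emph{strip}: a map $W\colon[0,1]^2\to M$ together with two arcs $a,b$ in $\Sigma$, its \emph{edges}, such that $W(s,0)=F(a(s))$ and $W(s,1)=F(b(s))$.

Each double point $p$ gives a constant chord joining its two preimages. Let $D\subseteq P$ be the set of these chords. There is a preferred generator $o_p$ of $\OO$ at $p$, given by any orientations that make the intersection positive. Call a path in $P$ between distinct points $p,q\in D$ \emph{admissible} if it carries $o_p$ to $-o_q$. This is the usual condition that $p$ and $q$ have opposite signs. So a Whitney disc is a strip that represents an admissible path; we call $p$ and $q$ its \emph{corners}. Taken with the coefficient $o_q$, the path is a $1$-chain with boundary $o_p+o_q$. The reversed path gives the same class in $H_1(P,D;\OO)$.

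Following \cite{FQ,Stong}, a \emph{weak collection} is a family of Whitney discs in general position such that each double point is a corner of exactly one of them. The edges are immersed, cross one another only in transverse double points, and meet the preimages of double points of $F$ only at their ends. Each disc is a generically immersed bigon that leaves $F$ along nowhere zero normal vector fields, and its interior is transverse to $F$. The discs need not be framed. Boundary twists and pushing crossings off the ends of edges make any weak collection convenient \cite[proof of Lemma~7.6]{KPRT}. These operations are homotopies of the paths in $P$.

A weak collection $\W$ has a class $[\W]$ in the set
\[
\NN(F):=\Big\{\xi\in H_1(P,D;\OO)\ \Big|\ \partial\xi=\sum_{p\in D}o_p\Big\}.
\]
When $\mu(F)=0$ this set is nonempty, and $\HH(F)$ acts on it freely and transitively by addition.

A loop in $P$ is a \emph{band}: a map to $M$ of an interval bundle over the circle, together with a lift of its boundary to $\Sigma$. The fibres are the chords. An \emph{orientation} of a band is a choice of coefficient, generating $\OO$, that makes the loop a $1$-cycle. One exists if and only if the value of $w_1(M)$ on the core equals that of $w_1(\Sigma)$ on the boundary, which is the condition imposed on bands in \cite[Definition~5.9]{KPRT}. By Lemma~\ref{lem:H1}, every element of $\HH(F)$ is the class $[\BB]$ of a finite family $\BB$ of oriented bands. We put bands in general position in the same way as Whitney discs.

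\section{The combinatorial formula}\label{sec:formula}

In this section we define $\tau$ and $\Theta$ and prove Theorem~\ref{thm:values}. The proof of one statement, Proposition~\ref{prop:homology}, is deferred to Section~\ref{sec:homology}.

\subsection{Local contributions}

Let $W$ be a Whitney disc or an oriented band. A \emph{labelling} of one of its chords consists of a lift to $\wt M$, an ordering of the two ends, and a local orientation of $\Sigma$ at each end. The ends then determine a pair $(x,y)$ of signed sheets, the \emph{type} of the labelling.

A labelling also determines a generator of $\OO$. We direct both edges of $W$ so that this generator is the coefficient of the chain $W$. Near the chord, we orient $W$ so that the direction of the first edge is the boundary orientation. On a Whitney disc a labelling extends over all the chords, and both edges run from the negative corner to the positive corner.

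\subsubsection*{Interior points}
Let $r\in\Int W\pitchfork F$, and label the chord through $r$. Orient the sheet through the lift of $r$ so that it meets $W$ positively, and let $z_r$ be the resulting signed sheet. Reversing either local orientation, or interchanging the ends, reverses $W$. Translating the lift by an orientation-reversing element of $\pi$ reverses both $W$ and the ambient orientation. Thus the changes of labelling take $(x,y,z_r)$ to
\begin{equation}\label{eq:relabel}
(-x,y,-z_r),\qquad(x,-y,-z_r),\qquad(y,x,-z_r),\qquad(gx,gy,gz_r).
\end{equation}
Hence $I(r):=\Y{x,y,z_r}\in T(F)$ is independent of the labelling. For a labelled Whitney disc we put $c(W):=\sum_r z_r\in\Lambda$.

\subsubsection*{Crossings}
Let $r\in\Sigma$ be a crossing of two branches $a,a'$ of edges, possibly of the same disc or band. Choose a locally oriented lift of $r$ to $\wt\Sigma$. Label each of the two chords ending at $r$ so that this is its first end. If the types are $(x,y)$ for $a$ and $(x,z)$ for $a'$, set
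\[
J(r):=-\sign(\dot a,\dot a')\,\Y{x,y,z}.
\]
This is independent of the choices. Interchanging the branches changes the sign of both factors, and so does reversing the orientation at a second end. Reversing the orientation at $r$ also reverses both directions, so again both factors change sign. A translation reverses both directions or neither.

\subsubsection*{Twisting}
Let $W$ be a labelled Whitney disc with edges $a,b$. Let $u_a,u_b$ be the normal fields along which $W$ leaves $F$. Choose $n_a,n_b$ tangent to $\Sigma$ so that $(\dot a,n_a)$ and $(\dot b,n_b)$ are positive. Let $v_b$ be normal to both $F$ and $W$ along $b$, with $(v_b,u_b,\dot b,n_b)$ positive in $\wt M$. We have $u_b=\dot a$ at the negative corner and $u_b=-\dot a$ at the positive corner, so $v_b=n_a$ at both. Therefore $n_a$ and $v_b$ form a section of the normal bundle of $W$ over $\partial W$, the \emph{Whitney section}. Let $e(W)\in\Z/2$ be the relative Euler number of this section, reduced modulo two. The element
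\[
\phi(W):=\Y{x,x,y}
\]
has order at most two and is independent of the labelling. It is defined for bands as well.

We use three standard facts; see \cite[Sections~1.3 and~1.4]{FQ} for the twisting operations.
\begin{enumerate}
\item An interior twist changes the integral relative Euler number by $\pm2$ and leaves $c(W)$ unchanged.
\item A boundary twist along $a$ rotates $u_a$ once, changes $e(W)$ by one, and changes $c(W)$ by $\pm x$. Both signs can be achieved. Along $b$ the change in $c(W)$ is $\pm y$.
\item The frames $(\dot a,u_a)$ and $(u_b,\dot b)$, joined at the corners in a fixed way, combine with the Whitney section to frame $T\wt M$ along $\partial W$. Up to a universal constant, $e(W)$ is the obstruction in $\pi_1(SO(4))=\Z/2$ to extending this framing over $W$. This follows by splitting $W^*T\wt M$ into tangent and normal bundles.
\end{enumerate}
In particular $e(W)$, like the intersection number $c(W)$, depends only on a collar of $\partial W$ and on the homotopy class of $W$ relative to that collar.

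\begin{definition}\label{def:tau}
For a weak collection $\W$, define
\[
\tau(F,\W):=\sum_{r\in\Int\W\pitchfork F}I(r)+\sum_{r\in\partial\W\pitchfork\partial\W}J(r)+\sum_{W\in\W}e(W)\phi(W)\in T(F),
\]
where each crossing is counted once.
\end{definition}

For a convenient collection only the first sum is present. In that case the homomorphism $T(F)\to\Z/2$ that sends every triple of signed sheets to $1$ takes $\tau(F,\W)$ to $t(F,\W)$.

\begin{proposition}\label{prop:homology}
If $\W$ and $\W'$ are weak collections for $F$ with $[\W]=[\W']\in\NN(F)$, then $\tau(F,\W)=\tau(F,\W')$.
\end{proposition}

\subsection{The contribution of bands}

The following is the band fibre finger move of \cite[Construction~7.2]{KPRT}, arranged so as to respect orientations.

\begin{construction}\label{con:finger}
Let $B$ be an oriented band. Choose a fibre that avoids all intersection points and crossings. Near this fibre take coordinates $(s,t,p,q)$ in which $B$ is $\{(s,t,0,0)\mid0\leq t\leq1\}$ and the two pieces of $F$ are $\{(s,0,p,0)\}$ and $\{(s,1,0,q)\}$. The coordinates orient $M$ and both pieces, so they determine a direction along $B$. We arrange that this is the direction of increasing $s$. If it is not, we change coordinates by rotating the $(p,q)$-plane through a half turn as $t$ goes from $0$ to $1$; this reverses exactly one of the three orientations.

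Replace the first piece of $F$ by $\{(s,h(s,p),p,0)\}$, where $h$ is a radial bump function with small support and maximum slightly greater than $1$. This is a finger move. The new double points lie at the two values $s=\pm s_0$ with $h(s,0)=1$, and their signs are those of $\partial h/\partial s$. So the one at $s_0>0$ is negative. In the plane $p=q=0$, the standard Whitney disc is $U_B:=\{1\leq t\leq h(s,0)\}$.

Removing $\{t<h(s,0)\}$ from $B$ leaves a strip $W_B$, which runs from $s_0$ around $B$ to $-s_0$. Since $\OO$ is trivial along $B$, this strip is also a Whitney disc, and its direction agrees with that of $B$. Thus
\begin{equation}\label{eq:WB}
[W_B]=[U_B]+[B].
\end{equation}
Define $e(B):=e(W_B)$.
\end{construction}

The next definition is modelled on the mod~$2$ function in \cite[Definition~5.12]{KPRT}.

\begin{definition}\label{def:Theta}
For a weak collection $\W$ and a finite family $\BB$ of oriented bands, define
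\[
\Theta_\W(\BB):=\sum_{r\in\Int\BB\pitchfork F}I(r)+\sum_{r\in\partial\BB\pitchfork\partial\W}J(r)+\sum_{r\in\partial\BB\pitchfork\partial\BB}J(r)+\sum_{B\in\BB}e(B)\phi(B).
\]
For two families, put $\lambda_\Sigma(\BB,\BB'):=\sum_{r\in\partial\BB\pitchfork\partial\BB'}J(r)$.
\end{definition}

Apply Construction~\ref{con:finger} to every band in $\BB$. This gives an immersion $F_\BB$ with a weak collection $\W_\BB:=\W\cup\{W_B\}$. Comparing terms, we have
\begin{equation}\label{eq:realise}
\tau(F_\BB,\W_\BB)=\tau(F,\W)+\Theta_\W(\BB).
\end{equation}

\begin{lemma}\label{lem:function}
Suppose that $\mu(F)=0$.
\begin{enumerate}[(i)]
\item There is a well defined function $\tau_F\colon\NN(F)\to T(F)$ with
\[
\tau_F([\W]+[\BB])=\tau(F,\W)+\Theta_\W(\BB)
\]
for all $\W$ and $\BB$. In particular $\Theta_\W(\BB)$ depends only on $\W$ and $[\BB]\in\HH(F)$.
\item Let $F'$ be obtained from $F$ by a finger move with standard disc $U$. Then $\xi\mapsto\xi+[U]$ is a bijection $\NN(F)\to\NN(F')$, and $\tau_{F'}(\xi+[U])=\tau_F(\xi)$.
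\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $[\W]+[\BB]=[\W']+[\BB']$, with any choices in Construction~\ref{con:finger}. A small perturbation changes none of the counts, so we may assume that the fingers for each side miss the discs, bands, and fingers for the other. Perform all the finger moves. The resulting immersion has two weak collections
\[
\W\cup\{W_B\}_{B\in\BB}\cup\{U_{B'}\}_{B'\in\BB'}\qquad\text{and}\qquad\W'\cup\{U_B\}_{B\in\BB}\cup\{W_{B'}\}_{B'\in\BB'}.
\]
They are homologous by \eqref{eq:WB}, and the standard discs contribute nothing to $\tau$. So (i) follows from Proposition~\ref{prop:homology} and \eqref{eq:realise}.

The map in (ii) is equivariant for $\HH(F)\cong\HH(F')$, hence bijective. Represent $\xi$ by discs $\W$ and bands $\BB$ that miss the finger. Then $\W\cup\{U\}$ and $\BB$ represent $\xi+[U]$, and give the same counts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:values}]
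The set $V(F)$ is the image of $\tau_F$. By Lemma~\ref{lem:function}\,(ii) it is preserved by finger moves and their inverses, and so by regular homotopies. Hence every $\tau(F',\W')$ lies in $V(F')=V(F)$. Conversely, by \eqref{eq:realise} every element of $V(F)$ has the form $\tau(F_\BB,\W_\BB)$. By Proposition~\ref{prop:homology}, making $\W_\BB$ convenient does not change this value.

Directly from Definition~\ref{def:Theta},
\[
\Theta_\W(\BB\sqcup\BB')=\Theta_\W(\BB)+\Theta_\W(\BB')+\lambda_\Sigma(\BB,\BB').
\]
Therefore $\lambda_\Sigma(\BB,\BB')$ depends only on $[\BB]$ and $[\BB']$. By its definition it is symmetric, and additive under disjoint union.
\end{proof}

\section{Proof of homology invariance}\label{sec:homology}

To prove Proposition~\ref{prop:homology}, we show that $\tau$ is preserved by two operations on weak collections, and then that these operations generate the relation of homology. The local calculations for the first operation follow the pattern of \cite{ST01}.

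\begin{lemma}\label{lem:homotopy}
Replacing a disc $W\in\W$ by a disc $W'$ that is homotopic to it, as a path in $P$ relative to its ends, does not change $\tau(F,\W)$.
\end{lemma}

\begin{proof}
Lift the homotopy to $\Po$ and label it, with type $(x,y)$.

First suppose that the homotopy fixes both edges. A boundary twist changes $\tau$ by $\pm\Y{x,y,x}+\Y{x,x,y}$ or by $\pm\Y{x,y,y}+\Y{x,x,y}$. Both vanish, by \eqref{T2} and \eqref{T3}. Along each edge, the normal fields of $W$ and $W'$ agree at the corners, so they differ by a whole number of rotations. After boundary twists and a deformation of the collars, the two discs have the same collar and are homotopic relative to it. They then have the same $c$, the same $e$, and the same crossings.

In general, we first make the edges of $W$ and $W'$ agree near their ends, by an ambient isotopy that preserves $F$ and is supported near the corners. We may move the two edges one after the other. By general position, the homotopy of an edge, say $a$, can then be deformed to a sequence of the moves (a), (b), and (c) below, all fixed near its ends. In each move we carry $W$ along: extend $u_a$ over the homotopy, use the collar over the new edge, and add the track of the inner boundary of the collar to the disc.

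\smallskip
(a) \emph{A regular homotopy that avoids the preimages of double points.} The track misses $F$ and the boundary framing varies continuously, so $c$ and $e$ are unchanged. Crossings appear or disappear in pairs, with equal types and opposite signs.

\smallskip
(b) \emph{Adding or removing a small curl.} Again the track misses $F$. The frame $(\dot a,n_a)$ gains one full rotation, so $e$ changes by one. The crossing of the curl contributes $\pm\Y{x,y,y}$. The total change is zero by \eqref{T3}.

\smallskip
(c) \emph{Passing over a preimage of a double point.} This point is an end of a unique edge $a'$, which may belong to $W$ itself. Label the disc of $a'$ so that $a'$ is its first edge, with the lift and local orientation of the moving part of $a$. Choose the second local orientation so that this corner is positive, and let the type be $(x,z)$. Let $\delta\subseteq\Sigma$ be a small, positively oriented disc about the point. The move changes $a$ by $\varepsilon\,\partial\delta$, for some $\varepsilon=\pm1$, and changes $W$ by $\varepsilon$ times a normal push-off of $\delta$. The push-off meets $z$ once, positively. Since $a'$ is directed into $\delta$, we have $\partial\delta\cdot a'=1$. Therefore
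\begin{equation}\label{eq:pass}
c(W)\text{ changes by }\varepsilon z,\qquad\text{and the local crossing number }a\cdot a'\text{ changes by }\varepsilon.
\end{equation}
The move is a regular homotopy of $a$, so $e$ is unchanged. The change in $\tau$ is $\varepsilon\Y{x,y,z}-\varepsilon\Y{x,y,z}=0$.

\smallskip
These moves produce a disc $W''$ with the same edges as $W'$ and the same value of $\tau$ as $W$. Both $W'$ and $W''$ arise from $W$ by lifting the same homotopy of edges, up to deformation, through the fibration $\Po\to\Sigma\times\Sigma$. So they are homotopic with their edges fixed, and the first case applies.
\end{proof}

The second operation is the change of pairing used by Stong~\cite{Stong}. Paths are composed from left to right. Let $\alpha\colon p\to q$ and $\beta\colon p'\to q'$ be two different paths of a collection, each taken in either direction, and let $\gamma\colon p\to q'$ be any admissible path. The \emph{exchange along $\gamma$} replaces $\alpha$ and $\beta$ by the admissible paths
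\[
\gamma\colon p\to q'\qquad\text{and}\qquad\beta\gamma^{-1}\alpha\colon p'\to q.
\]
It preserves the class in $\NN(F)$.

\begin{lemma}\label{lem:exchange}
An exchange does not change $\tau$.
\end{lemma}

\begin{proof}
Label $\gamma$ so that $p$ is negative, with type $(x,y)$. Extend this labelling along $\alpha$ from $p$ and along $\beta$ from $q'$. Write $\gamma=\gamma_1\sigma\gamma_2$, where $\sigma$ is a short embedded strip that contains no intersection points or crossings. There are paths $\alpha_1$ and $\beta_1$ with
\[
\alpha\simeq\gamma_1\sigma\alpha_1,\qquad\beta\simeq\beta_1\sigma\gamma_2,\qquad\text{and hence}\qquad\beta\gamma^{-1}\alpha\simeq\beta_1\sigma\alpha_1.
\]
By Lemma~\ref{lem:homotopy}, we may represent $\alpha$ and $\beta$ by discs of this form. For the two occurrences of $\sigma$ use nearby parallel copies $\sigma_1,\sigma_2$ with disjoint edges. After shortening $\sigma$, no other edge comes near them. The exchange replaces $\sigma_1$ and $\sigma_2$ by two strips $C^1$-close to $\sigma$, one passing from $\sigma_1$ to $\sigma_2$ and the other from $\sigma_2$ to $\sigma_1$.

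The interiors of these four strips miss $F$, so the terms $I(r)$ are unchanged. The four strips have the same labelling and direction, so their Whitney sections correspond. Use one extension of this section on all four, and fixed extensions over the remaining pieces $\gamma_1,\gamma_2,\alpha_1,\beta_1$. Counting zeros shows that the sum of the two values of $e$ is unchanged. Finally, there is one new crossing near each edge of $\sigma$. These contribute $\pm\Y{x,y,y}\pm\Y{y,x,x}=0$.
\end{proof}

\begin{lemma}\label{lem:connect}
Let $X$ be a component of $P$ that contains $2n\geq4$ double points. Any two pairings of these points by admissible paths that have the same class in $H_1(X,D\cap X;\OO)$ are related by homotopies and exchanges.
\end{lemma}

\begin{proof}
Let $\alpha\colon p\to q$ and $\beta\colon p'\to q'$ be two paths of a pairing. After reversing $\alpha$ if necessary, there is an admissible path $\gamma\colon p\to q'$. Indeed, if a path $\gamma_0\colon p\to q'$ is not admissible, then $\alpha^{-1}\gamma_0$ is. For any admissible $\alpha'\colon p\to q$, exchanging along $\gamma$ and then along $\alpha'$ has the effect
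\begin{equation}\label{eq:two}
(\alpha,\beta)\longmapsto(\alpha',\ \beta\cdot\gamma^{-1}\alpha\alpha'^{-1}\gamma).
\end{equation}

We insert the paths of the second pairing into the first, one at a time. If the ends of the next path lie on two different paths, one exchange suffices. If they lie on the same path, we use \eqref{eq:two}, taking for $\beta$ any other path that has not yet been matched. In this way we make $n-1$ of the paths agree. The remaining paths are then $\beta\colon p'\to q'$ and $\beta k$, for some $k\in K\leq G=\pi_1(X,q')$ that is trivial in $H_1(X;\OO)$.

Fix another path $\alpha$ of the pairing, and choose $\gamma$ as above. By Lemma~\ref{lem:H1}, it suffices to multiply $\beta$ on the right by a commutator in $K$, or by the square of an element of $G\sm K$, while restoring $\alpha$.

Let $k_1,k_2\in K$. Choose $\alpha'$ with $\gamma^{-1}\alpha\alpha'^{-1}\gamma=k_1$ and apply \eqref{eq:two}. Then return from $\alpha'$ to $\alpha$ by \eqref{eq:two}, using $\gamma k_2$ in place of $\gamma$. The result is $(\alpha,\beta k_1k_2^{-1}k_1^{-1}k_2)$.

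Let $h\in G\sm K$. The path $\zeta:=\gamma h^{-1}\beta^{-1}\colon p\to p'$ is admissible. Exchange along $\gamma$, then $\zeta$, and then $\alpha$, reversing the second path after each step. This gives
\[
(\alpha,\beta)\longmapsto(\gamma,\ \alpha^{-1}\gamma\beta^{-1})\longmapsto(\zeta,\ \gamma^{-1}\zeta\beta\gamma^{-1}\alpha)\longmapsto(\alpha,\ \zeta^{-1}\gamma\beta^{-1}\zeta^{-1}\gamma).
\]
Since $\zeta^{-1}\gamma=\beta h$, the last pair is $(\alpha,\beta h^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:homology}]
For each component of $P$ that contains exactly two double points, perform a finger move along a chord in that component, away from $\W$ and $\W'$. Add its standard disc to both collections. This preserves the hypothesis and both values of $\tau$. Now apply Lemma~\ref{lem:connect} in each component that contains double points, followed by Lemmas~\ref{lem:homotopy} and~\ref{lem:exchange}.
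\end{proof}

\section{The proof of the stable surface embedding theorem}\label{sec:main}

\subsection{Ingredients}

We first realise the relations of $T(F)$ geometrically. For spheres this was done in \cite[Theorem~2]{ST01}; compare also the transfer move of \cite[Construction~7.1]{KPRT}. On a general surface we need the following observation.

A path between two distinct interior points of a surface is homotopic, relative to its ends, to an embedded arc avoiding any other given finite set of points. To see this, push its self-crossings off its initial point, in order. The edges of a convenient collection are disjoint embedded arcs in $\Int\Sigma$, so they may be collapsed to points when this observation is applied.

\begin{lemma}\label{lem:slide}
Let $W$ and $W'$ be distinct discs of a convenient collection, with labellings of types $(x,y)$ and $(x,z)$, and let $\varepsilon=\pm1$. Homotopies of $W$ and $W'$ produce a convenient collection in which $c(W)$ has changed by $\varepsilon z$ and $c(W')$ has changed by $\varepsilon y$.
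\end{lemma}

\begin{proof}
Let $a$ and $a'$ be the first edges. Some path in $\wt\Sigma$ joins their lifts and matches their local orientations. By the observation, we may take its projection to be an embedded arc with interior disjoint from all edges. We may arrange that this arc leaves $a$ on whichever side we wish, and that it arrives at the positive end of $a'$.

Push $a$ along the arc and over the end of $a'$. For the appropriate choice of side, \eqref{eq:pass} shows that $c(W)$ changes by $\varepsilon z$. There is now exactly one crossing, and $a\cdot a'=\varepsilon$ there.

Next push $a'$ along the new edge $a$, starting at this crossing, and over the positive end of $a$. This changes $a'\cdot a$ from $-\varepsilon$ to $0$. By \eqref{eq:pass}, it changes $c(W')$ by $\varepsilon y$. The edges are again disjoint and embedded. Both values of $e$ are still zero, so interior twists make the discs framed.
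\end{proof}

\begin{lemma}\label{lem:algebraic}
Let $\W$ be a convenient collection with $\tau(F,\W)=0$. After finger moves on $F$, there is a convenient collection in which every disc has $c=0$.
\end{lemma}

\begin{proof}
A finger move can create a standard disc of any prescribed type. Formally adjoin to $\W$ infinitely many such discs of each type, all with $c=0$. Only finitely many of them will be created.

Let $E$ be the direct sum of one copy of $\Lambda$ for each disc, in which we record the value of $c$. For a labelled disc $L$ and $z\in\Lambda$, let $L[z]\in E$ be the element that has value $z$ on this disc, with respect to the labelling $L$, and is zero on the other discs. A change of labelling acts on $z$ as in \eqref{eq:relabel}. Let $E_0\leq E$ be generated by the elements
\begin{enumerate}
\item $L[z]+L'[y]$, for labellings $L,L'$ of distinct discs, of types $(x,y)$ and $(x,z)$;
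\item $L[x]+L[y]$, for $L$ of type $(x,y)$.
\end{enumerate}
Each generator can be added to, or subtracted from, the vector $\mathbf c\in E$ of values of $c$, while keeping the collection convenient. For (1) this is Lemma~\ref{lem:slide}. For (2), make one boundary twist along each edge, and restore the framing by interior twists. So it suffices to show that $\mathbf c\in E_0$.

For signed sheets $x,y,z$, let $\psi(x,y,z)\in E/E_0$ be the class of $L[z]$, where $L$ has type $(x,y)$. Any two choices of $L$ give the same class, namely that of $-L'[y]$ for a further disc $L'$ of type $(x,z)$. This also shows that $\psi(x,y,z)=-\psi(x,z,y)$. The function $\psi$ is odd in $z$. By \eqref{eq:relabel} it is odd in $x$ and $y$, antisymmetric in $x$ and $y$, and invariant under $\pi$. Finally, (2) gives $\psi(x,y,x)+\psi(x,y,y)=0$, which is \eqref{T3}.

Thus $\psi$ induces a homomorphism $T(F)\to E/E_0$. It takes $\tau(F,\W)$ to the class of $\mathbf c$, so $\mathbf c\in E_0$.
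\end{proof}

The next step is Casson's argument for turning algebraic disjointness into geometric disjointness; compare \cite[Lemma~4.2]{KPRT}.

\begin{lemma}\label{lem:geometric}
If $F$ has a convenient collection $\W$ in which every disc has $c=0$, then $\km(F)=0$.
\end{lemma}

\begin{proof}
We induct on the number of points of $\Int\W\pitchfork F$. Suppose that the interior of $W\in\W$ meets $F$. Since $c(W)=0$, there are two intersection points $r\neq r'$ on $W$ with $z_r=-z_{r'}$. So their lifts are joined by a path in $\wt\Sigma$ along which they have opposite signs. Take its projection to be an embedded arc $\rho$ that avoids all edges and all other intersection points.

Together with an arc in $W$, the arc $\rho$ forms a loop that lifts to $\wt M$. This loop bounds an immersed Whitney disc $Z$ for $r$ and $r'$, which we frame by boundary twists. Remove each point of $\Int Z\pitchfork F$ by a finger move of $F$ along $Z$ and across $\rho$, avoiding $\W$. Add the standard discs of these finger moves to $\W$. The collection stays convenient, and its interiors acquire no new intersections with $F$.

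Now perform the Whitney move on $W$ across $Z$. This is a regular homotopy of $W$ relative to its boundary. It removes $r$ and $r'$, and creates intersections only among the Whitney discs. The hypothesis is preserved, so the induction proceeds.
\end{proof}

Lastly we compute the effect of spheres. Let $\kappa$ be a labelled chord of type $(x,y)$, and let $A\in\pi_2(\wt M)$. Write $b_{\kappa,A}\in\HH(F)$ for the class of the loop of chords at $\kappa$ that has fixed ends and sweeps out $A$. Write $A\cdot F\in\Lambda$ for the sum of the signed sheets that $A$ meets.

\begin{lemma}\label{lem:spheres}
For every $\xi\in\NN(F)$,
\[
\tau_F(\xi+b_{\kappa,A})=\tau_F(\xi)+\Y{x,y,A\cdot F}+w_2(A)\Y{x,x,y}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:WB} and Lemma~\ref{lem:function}, after finger moves we may assume that $\xi$ is the class of a weak collection containing the standard disc $U$ of a finger move along $\kappa$. Tube $U$ into $A$. This changes the class by $b_{\kappa,A}$, changes $c(U)$ by $A\cdot F$, and changes $e(U)$ by $w_2(A)$.
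\end{proof}

\subsection{Proof of the theorem}

\begin{mainagain}
Let $F$ be as in Convention~\ref{convention}, with $\mu(F)=0$, and let $\W$ be any convenient collection for $F$. The following are equivalent.
\begin{enumerate}[(i)]
\item $\km(F)=0$.
\item The equation $\tau(F,\W)+\Theta_\W(b)=0$ has a solution $b\in\HH(F)$.
\item $F$ is stably regularly homotopic to an embedding.
\end{enumerate}
\end{mainagain}

\begin{proof}
Assume (ii), and represent $b$ by $\BB$. Then $F_\BB$ is obtained from $F$ by finger moves. By \eqref{eq:realise} and Proposition~\ref{prop:homology}, it has a convenient collection with $\tau=0$. Lemmas~\ref{lem:algebraic} and~\ref{lem:geometric} give (i).

Assume (i). After finger moves, there is a convenient collection whose interiors miss the surface. We apply Norman's trick~\cite{Norman}, as in \cite{Sch}. A small ball about an intersection or self-intersection point of the Whitney discs meets them in two discs bounded by a Hopf link. Replace the ball by $(S^2\times S^2)\sm\Int D^4$. There the Hopf link bounds two disjoint embedded discs that induce the same framings. After doing this at every such point, the Whitney discs are disjoint, embedded, and framed, so Whitney moves give an embedding. The complement of the surface is connected, so the balls can be moved away from the support of the initial finger moves. This proves (iii).

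Assume (iii). Write $M_n:=M\#n(S^2\times S^2)$ for the manifold in which $F$ is regularly homotopic to an embedding, and let $M^\circ$ be the punctured copy of $M$ inside it. We may assume that $\W\subseteq M^\circ$. The group $T(F)$ is the same in $M$ and in $M_n$. An embedding has the empty collection of Whitney discs, so Theorem~\ref{thm:values} gives a family $\BB$ of oriented bands in $M_n$ with $\tau(F,\W)+\Theta_\W(\BB)=0$.

The inclusion $M^\circ\subseteq M_n$ is an isomorphism on fundamental groups. So we may move one fibre $\kappa$ of each band into $M^\circ$, and the remaining $2$-cell then has boundary null-homotopic in $M^\circ$. The $\Z[\pi]$-module $\pi_2(M_n)$ is generated by the image of $\pi_2(M^\circ)$ and the factors of the summands $S^2\times S^2$. Hence the class of each band is that of a band in $M^\circ$, plus a class $b_{\kappa,A}$ in which $A$ is a sum of translates of these factors. Such an $A$ has $A\cdot F=0$ and $w_2(A)=0$. By Lemma~\ref{lem:spheres}, the bands in $M^\circ$ solve the same equation. This proves (ii).
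\end{proof}

\section{Homotopy versus regular homotopy}\label{sec:homotopy}

We use the following parts of \cite[Lemma~2.24 and Theorem~2.32]{KPRT}, for a generic immersion $f$ of a connected surface.
\begin{enumerate}
\item Homotopic generic immersions become regularly homotopic after cusps are added to them.
\item A cusp changes the coefficient $\mu(f)_1$ of $1\in\pi$ by $\pm1$. This coefficient lies in $\Z$ if the sheets of $f$ are orientable and $f^*w_1(M)=0$, and in $\Z/2$ otherwise.
\item If the sheets are orientable, or if $f^*w_1(M)\neq0$, then $\mu(f)_1$ determines the regular homotopy class of $f$ within its homotopy class.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:homotopy}]
The set $I$ indexes the components with nonorientable sheets. Two cusps of opposite sign cancel by a regular homotopy. So the facts above show that every generic immersion with $\mu=0$ that is homotopic to $F$, in any stabilisation of $M$, is regularly homotopic there to some $F_{\mathbf k}$. By Theorem~\ref{thm:main}, it remains to show that $V(F_{\mathbf k})$ depends only on $\mathbf k$ modulo $4$. We adapt the argument of \cite[Construction~6.1]{KPRT}.

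Fix $i\in I$. In the chosen chart, take a small ball $Q$ that meets $F$ in a flat disc, and add four positive cusps inside $Q$. The sheet through a lift of $Q$ is nonorientable, so its signed sheet $x$ satisfies $x=-x$. Dragging one end of a short chord around an orientation-reversing loop in this sheet gives a loop $\ell$ in $P$ along which $\OO$ is nontrivial. Pair the four new double points by two Whitney discs $W_1,W_2$, each of which follows $\ell$ once and otherwise stays in $Q$. Choose them to be close parallel copies outside $Q$.

Both discs have type $(x,x)$, so every term of $\tau$ that involves either of them has order at most two. Let $\theta\in T(F)$ be the sum of the terms that involve no other Whitney disc. Then $2\theta=0$.

For any $\mathbf k$, place the cusps of $F_{\mathbf k}$ away from $Q$, from the two discs, and from the thin regions between their parallel edges. This leaves $\theta$ unchanged. Whitney discs and bands for $F_{\mathbf k}$ can be chosen to miss $Q$. Their edges cross those of $W_1\cup W_2$ in pairs, and the two contributions of each pair cancel. Hence increasing $k_i$ by two translates $V(F_{\mathbf k})$ by $\theta$. Increasing it by four therefore leaves $V(F_{\mathbf k})$ unchanged.
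\end{proof}

\section{Examples and applications}\label{sec:applications}

We begin with the cases in which the equation simplifies, and then turn to those in which it does not.

\begin{example}[Dual spheres]\label{ex:duals}
We recover Theorem~\ref{thm:KPRT}\,(b). Let $R\leq T(F)$ be generated by the elements $\Y{x,y,A\cdot F}+w_2(A)\Y{x,x,y}$. By Lemma~\ref{lem:spheres}, $V(F)$ is a union of cosets of $R$. Call a signed sheet twisted if it lies over $F^\tw$. Let $\epsilon\colon T(F)\to\Z/2$ send a triple of signed sheets to $1$ exactly when all three are twisted.

Suppose that $F$ has algebraically dual spheres. Then each signed sheet $z$ equals $A\cdot F$ for some $A$, with $w_2(A)=1$ if $z$ is twisted and $w_2(A)=0$ if not. So every triple with an untwisted entry lies in $R$. For twisted $x,y,z$ we have, modulo $R$,
\[
\Y{x,y,z}\equiv\Y{x,x,y}\equiv\Y{x,x,x}\qquad\text{and}\qquad\Y{x,x,y}=\Y{y,y,x}\equiv\Y{y,y,y}.
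\]
It follows that $\ker\epsilon\subseteq R$. Hence $\km(F)=0$ if and only if $0\in\epsilon(V(F))$.

The map $\epsilon$ kills every term that involves a component outside $F^\tw$. By Theorem~\ref{thm:values}, $\epsilon(V(F))$ is therefore the set of values of $t$ on the regular homotopy class of $F^\tw$. By Theorem~\ref{thm:KPRT}\,(a), this set is $\{t(F^\tw,\W^\tw)\}$ if $F^\tw$ is $b$-characteristic, and is $\Z/2$ otherwise.
\end{example}

\begin{example}[One sheet]
Suppose that $\Sigma$ is connected, $\pi_1(\Sigma)\to\pi$ is onto, and $\mu(F)=0$. There is a single sheet, so $T(F)\cong\Z/2$ and $\tau=t$. Thus $\km(F)=t(F,\W)$ if $F$ is $b$-characteristic, and $\km(F)=0$ otherwise, whether or not $F$ has a dual sphere.
\end{example}

\begin{example}[Discs, spheres, and annuli]\label{ex:discs}
Suppose that $\mu(F)=0$ and that each $\Sigma_i$ is a disc, a sphere, or an annulus. Any two finite families of loops in $\Sigma$ can be homotoped apart, so $\lambda_\Sigma=0$. Then $\Theta_\W$ is a homomorphism, and the class of $\tau(F,\W)$ in its cokernel is a complete obstruction, as in \cite{ST01,Sch}.

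Suppose further that $\Sigma$ consists of discs, that $\pi$ is torsion-free, and that $\pi_2(M)=0$. The components of $\Po$ are simply connected, and reversal preserves only those containing a constant chord $(s,\mathrm{const},s)$. So $\HH(F)$ is generated by M\"obius bands that lie in small balls meeting $F$ in flat discs. On such a band $\Theta_\W$ is a multiple of some $\Y{x,x,x}$. The coefficient in $\Z/2$ can be computed for a flat disc in $D^4$. That disc is $b$-characteristic by \cite[Lemma~5.18]{KPRT}, so the coefficient is zero. Hence $V(F)$ is a single element.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:tube}]
The map $F^+\colon\Sigma^+\to M$ agrees with $F$ outside a small ball $Q$. It meets $Q$ in an unknotted punctured torus, contained in a $3$-dimensional slice $Q^3$. Let $\alpha,\beta$ be simple curves on this torus that cross once and bound discs $D_\alpha,D_\beta$ on its two sides in $Q^3$. The map $F^+$ is homotopic to the composite of $F$ with the collapse $\Sigma^+\to\Sigma$. This identifies the groups $\Lambda$ and $T$ of the two maps. By \eqref{T1} we may assume that $x$ is the signed sheet through a chosen lift of $Q$. Direct the curves so that $\alpha\cdot\beta=-1$.

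Let $\gamma\in\{\alpha,\beta\}$, and let $\kappa$ be a labelled chord of type $(x,y)$ that starts in the chosen lift of $Q$, next to $\gamma$. Push a finger from the second end of $\kappa$ through the torus, so that its standard disc $U$ lies in $Q^3$ on the same side as $D_\gamma$. Inside $Q^3$, form the boundary connected sum of $U$, along its first edge, with a parallel copy of $D_\gamma$. Call the result $U(\gamma,\kappa)$. Turning the finger through a half turn if necessary, we arrange that its first edge follows the direction of $\gamma$. The interior of $U(\gamma,\kappa)$ misses the surface, and its normal field in $Q^3$ extends the Whitney section. So $c=0$ and $e=0$ for this disc. Put
\[
b(\gamma,\kappa):=[U(\gamma,\kappa)]-[U]\in\HH(F^+).
\]
This is the loop of chords whose first end travels around $\gamma$ while the chord sweeps across $D_\gamma$. Reversing the second local orientation of $\kappa$ changes its sign.

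We claim that these classes generate the kernel of $\HH(F^+)\to\HH(F)$. Up to homotopy, $\Sigma$ is obtained from $\Sigma^+$ by attaching the $2$-cells $D_\alpha,D_\beta$ and one $3$-cell. So the homotopy fibres of $\Sigma^+\to\Sigma$ are connected, and their fundamental groups are generated by these two $2$-cells, joined to the basepoint along arbitrary paths. Each homotopy fibre of $P(F^+)\to P(F)$ is a product of two such fibres, and $\OO$ is pulled back from $P(F)$. The claim follows from the exact sequence of low degree terms in the Serre spectral sequence.

After finger moves away from $Q$, any element of $\NN(F)$ is represented by a weak collection $\W'$ that misses $Q$. By the claim, after further finger moves, any element of $\NN(F^+)$ is represented by a collection
\[
\W'\cup\{U(\alpha,\kappa_j)\}_j\cup\{U(\beta,\kappa'_k)\}_k,
\]
where we use disjoint parallel copies of $\alpha$, and likewise of $\beta$. Let $\kappa_j$ have type $(x,y_j)$ and let $\kappa'_k$ have type $(x,z_k)$. The only new terms of $\tau$ come from one crossing for each pair $(j,k)$. They sum to $\Y{x,\sum_jy_j,\sum_kz_k}$. The collection $\W'$ and the chords are arbitrary, and every element of $\Lambda$ is a sum of signed sheets. The theorem now follows from Lemma~\ref{lem:function}.
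\end{proof}

For the remaining results we need to realise elements of $T$ by discs, as in \cite[Section~1.2]{Sch}.

\begin{construction}\label{con:borromean}
Let $M$ be $D^4$ or $S^1\times D^3$, and start with disjoint flat discs bounded by an unlink. The Borromean rings bound three discs in a $4$-ball with just two double points, between the first and second discs, paired by a framed Whitney disc that meets the third disc once. Place a copy near $\partial M$, and join its three components to the given discs by bands in $\partial M$, pushed slightly into $M$. Choosing the bands and orientations appropriately adds any given triple $\Y{x,y,z}$ of signed sheets to $\tau$. By repeating this, we realise any element of $T$, and do so algorithmically.
\end{construction}

\begin{proof}[Proof of Corollary~\ref{cor:nonlinear}]
For a disc in $S^1\times D^3$ we have $\Lambda=\Z[\Z]\cdot x$. Let $S\subseteq T$ be the set of sums $\sum_{r=1}^g\Y{x,u_r,v_r}$. We have $S=-S$, and $S$ generates $T$ by \eqref{T1}.

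For $N\geq3$, the group $T$ surjects onto the $\Z/N$-coinvariants of $\bigwedge^3\mathbb F_2[\Z/N]$. This vector space has one basis element for each orbit of three-element subsets of $\Z/N$, so its dimension is at least $(N-1)(N-2)/6$. The image of $S$ has at most $2^{2gN}$ elements. Taking $N$ large, we find an element $\tau_0\in T\sm S$.

Realise $\tau_0$ by a disc using Construction~\ref{con:borromean}, and add $g$ trivial tubes to obtain $F$. By Example~\ref{ex:discs} and Theorem~\ref{thm:tube}, $V(F)=\tau_0+S$. This set does not contain zero, so $\km(F)=1$. A homomorphism that is constant on it vanishes on $S$, and hence on $T$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:links}]
Form $F$ by adding $g_i$ trivial tubes to the $i$th disc of $\Delta$. In a simply connected space, a map of a connected oriented surface is determined up to homotopy, relative to its boundary, by its homology class. So surfaces as in the statement are homotopic to $F$ in the stabilised ball. They are regularly homotopic to $F$, by fact (3) of Section~\ref{sec:homotopy}. Conversely, an embedding stably homotopic to $F$ has null-homologous components.

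By Theorem~\ref{thm:main}, the surfaces therefore exist if and only if $\km(F)=0$, that is, $0\in V(F)$. By Example~\ref{ex:discs} and Theorem~\ref{thm:tube}, this is the stated equation, after changing the signs of the $u_{ir}$.
\end{proof}

Theorem~\ref{thm:undecidable} rests on the following algebraic statement.

\begin{lemma}\label{lem:undecidable}
No algorithm decides, given $g_1,\dots,g_m\geq0$ and $\omega\in\bigwedge^3\Z^m$, whether $\omega=\sum_i x_i\wedge\omega_i$ with each $\omega_i\in\bigwedge^2\Z^m$ a sum of $g_i$ elements of the form $u\wedge v$.
\end{lemma}

\begin{proof}
A \emph{pair system} consists of finitely generated free abelian groups $L_1,\dots,L_n$ and, for each $k<l$, one equation
\[
\beta_{kl}(u_k,u_l)=t_{kl}
\]
in the unknowns $u_k\in L_k$. Here $\beta_{kl}$ is an integral bilinear form and $t_{kl}\in\Z$. We first show that solubility of pair systems is undecidable.

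By Matiyasevich's theorem~\cite{Matiyasevich}, no algorithm decides whether an integer polynomial has an integer zero. By adding variables, any polynomial equation becomes a system of equations $X_aX_b=\ell(X)$, where $X=(X_0,\dots,X_N)$, $X_0=1$, and each $\ell$ is a linear form. Take as unknowns the vector $X$ and two scalars $p,p'$, subject to $pp'=1$ and $pX_0=1$. For each equation $X_aX_b=\ell(X)$, add unknown vectors $Y=(Y_0,Y_1)$ and $Z=(Z_0,Z_1)$, subject to
\[
pY_0=1,\quad pZ_0=1,\quad X_0Y_1-X_aY_0=0,\quad Y_0Z_1-Y_1Z_0=0,\quad X_bZ_1-\ell(X)Z_0=0.
\]
No pair of unknowns is used twice, and we give each unused pair the equation $0=0$. In any solution we may assume that $p=1$, by changing all signs. Then $X_0=Y_0=Z_0=1$ and $Z_1=Y_1=X_a$. So this pair system is soluble exactly when the original system is.

Next we encode an arbitrary pair system. Put $L:=\bigoplus_kL_k$ and $U:=L\oplus L'\oplus L''$, where $L'$ and $L''$ are copies of $L$. Consider the direct summands
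\[
H_0:=L\oplus L'\qquad\text{and}\qquad H_k:=L_k\oplus L_k''\quad(1\leq k\leq n)
\]
of $U$. We have $H_0\cap H_k=L_k$, and $H_k\cap H_l=0$ for distinct $k,l\geq1$. Let $\beta$ be an alternating form on $L$ that restricts to $\beta_{kl}$ on $L_k\times L_l$ for $k<l$. Give $H_0$ the unimodular alternating form $\sigma_0$ with matrix $\left(\begin{smallmatrix}\beta&1\\-1&0\end{smallmatrix}\right)$. Give each $H_k$ any unimodular alternating form $\sigma_k$. Let $\eta_i:=\sum_ra_r\wedge b_r\in\bigwedge^2H_i$, for a symplectic basis $\{a_r,b_r\}$ of $(H_i,\sigma_i)$. A basis of $H_i$ is symplectic exactly when it gives this same element $\eta_i$.

Set $\Z^m:=U\oplus\Z e_0\oplus\dots\oplus\Z e_n$. Assign genus zero to the basis vectors of $U$, and genus $g_i:=\frac12\operatorname{rank}H_i$ to $e_i$. Put
\[
\omega:=\sum_{i=0}^ne_i\wedge\eta_i+\sum_{1\leq k<l\leq n}t_{kl}\,e_0\wedge e_k\wedge e_l.
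\]

Suppose that $\omega=\sum_ie_i\wedge\omega_i$ as in the statement. For a fixed $i$, write
\[
\omega_i=\sum_{r=1}^{g_i}\Big(a_r+\sum_jp_{rj}e_j\Big)\wedge\Big(b_r+\sum_jq_{rj}e_j\Big),\qquad a_r,b_r\in U.
\]
We compare terms according to their degree in the $e_j$. Degree one gives $\sum_ra_r\wedge b_r=\eta_i$. Contraction with $\eta_i$ maps $U^*$ onto $H_i$, so the span of the $2g_i$ vectors $a_r,b_r$ contains $H_i$. Since $H_i$ is a direct summand of rank $2g_i$, these vectors form a basis of $H_i$, which must be symplectic. Putting $u_{ij}:=\sum_r(p_{rj}b_r-q_{rj}a_r)\in H_i$ and expanding, we obtain
\begin{equation}\label{eq:omega}
\omega_i=\eta_i+\sum_je_j\wedge u_{ij}+\sum_{j<k}\sigma_i(u_{ij},u_{ik})\,e_j\wedge e_k.
\end{equation}
Degree two now gives $u_{ij}=u_{ji}$ for $i\neq j$. Hence $u_k:=u_{0k}$ lies in $L_k$, and $u_{kl}=0$ for distinct $k,l\geq1$. Degree three then says exactly that $\beta_{kl}(u_k,u_l)=t_{kl}$ for all $k<l$.

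Conversely, given a solution of the pair system, put $u_{0k}=u_{k0}=u_k$ and let all other $u_{ij}$ be zero. Define $\omega_i$ by \eqref{eq:omega}. Reversing the expansion shows that $\omega_i$ is a sum of $g_i$ elements $u\wedge v$, and we have $\omega=\sum_ie_i\wedge\omega_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
For $m$ discs in $D^4$ there is a surjection $T\to\bigwedge^3\Z^m$. Its kernel is generated by the elements $\Y{x_i,x_i,x_j}$, each of order at most two. Given $\omega\in\bigwedge^3\Z^m$, we can therefore list its finitely many preimages in $T$. Realise each of them as $\tau(L)$ for a link $L$, using Construction~\ref{con:borromean}.

The element $\omega$ decomposes as in Lemma~\ref{lem:undecidable} if and only if one of its preimages decomposes as in Corollary~\ref{cor:links}. By the proof of that corollary, this happens if and only if one of the corresponding immersions has $\km=0$. An algorithm computing $\km$ would thus contradict Lemma~\ref{lem:undecidable}.
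\end{proof}

\begin{thebibliography}{KPRT24}

\bibitem[CN20]{CN}
A.~Conway and M.~Nagel, \emph{Stably slice disks of links}, J. Topol. \textbf{13} (2020), 1261--1301.

\bibitem[Dax72]{Dax}
J.-P.~Dax, \emph{\'Etude homotopique des espaces de plongements}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{5} (1972), 303--377.

\bibitem[FQ90]{FQ}
M.~H.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton Mathematical Series, vol.~39, Princeton University Press, 1990.

\bibitem[HQ74]{HQ}
A.~Hatcher and F.~Quinn, \emph{Bordism invariants of intersections of submanifolds}, Trans. Amer. Math. Soc. \textbf{200} (1974), 327--344.

\bibitem[KPRT24]{KPRT}
D.~Kasprowski, M.~Powell, A.~Ray, and P.~Teichner, \emph{Embedding surfaces in $4$-manifolds}, Geom. Topol. \textbf{28} (2024), 2399--2482; arXiv:2201.03961.

\bibitem[KM61]{KM}
M.~A.~Kervaire and J.~W.~Milnor, \emph{On $2$-spheres in $4$-manifolds}, Proc. Nat. Acad. Sci. U.S.A. \textbf{47} (1961), 1651--1657.

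\bibitem[Kru26]{Krushkal}
V.~Krushkal, \emph{$4$-manifold topology: amenable groups}, preprint, arXiv:2612.25285.

\bibitem[Mat70]{Matiyasevich}
Yu.~V.~Matiyasevich, \emph{The Diophantineness of enumerable sets}, Dokl. Akad. Nauk SSSR \textbf{191} (1970), 279--282.

\bibitem[Mat78]{Matsumoto}
Y.~Matsumoto, \emph{Secondary intersectional properties of $4$-manifolds and Whitney's trick}, Proc. Sympos. Pure Math., vol.~32, Part~2, Amer. Math. Soc., 1978, 99--107.

\bibitem[Nor69]{Norman}
R.~A.~Norman, \emph{Dehn's lemma for certain $4$-manifolds}, Invent. Math. \textbf{7} (1969), 143--147.

\bibitem[Ope26]{OpenAI}
OpenAI, \emph{A boundary-only obstruction to four-dimensional disk embedding}, preprint, September 2026, github.com/openai/math.

\bibitem[Sch10]{Sch}
R.~Schneiderman, \emph{Stable concordance of knots in $3$-manifolds}, Algebr. Geom. Topol. \textbf{10} (2010), 373--432; numbering as in arXiv:0812.4696.

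\bibitem[ST01]{ST01}
R.~Schneiderman and P.~Teichner, \emph{Higher order intersection numbers of $2$-spheres in $4$-manifolds}, Algebr. Geom. Topol. \textbf{1} (2001), 1--29.

\bibitem[Sto94]{Stong}
R.~Stong, \emph{Existence of $\pi_1$-negligible embeddings in $4$-manifolds: a correction to Theorem~10.5 of Freedman and Quinn}, Proc. Amer. Math. Soc. \textbf{120} (1994), 1309--1314.

\end{thebibliography}
\end{document}
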